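\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\bD{{\mathbb D}}
\newcommand\bH{{\mathbb H}}
\newcommand\bV{{\mathbb V}}
\newcommand\bW{{\mathbb W}}
\newcommand\bfH{{\mathbf H}}
\newcommand\cG{{\mathcal G}}
\newcommand\cO{{\mathcal O}}
\newcommand\cS{{\mathcal S}}
\newcommand\cY{{\mathcal Y}}
\newcommand\wZ{{\widetilde Z}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

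\title{On the size of the non-abelian Hodge locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Engel and Tayou proved a finiteness and algebraicity theorem for integral variations of Hodge structure of fixed rank, with $\Q$-anisotropic monodromy, on the members of a family of varieties. We strengthen it in three ways. (1) On curves of genus $g$, in any rank at least $3$, the number of monodromy representations modulo the mapping class group lies between $(cg)^{2g}$ and $(Cg)^{2g}$. (2) The rank need not be fixed: unitary summands with infinite monodromy can be left uncounted, and the full rank is then $O(\log g)$, which is optimal. (3) For the finiteness of monodromy groups, the family can be replaced by a bound on the volume of the period image.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

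Let $\Pi_{g,k}$ be the fundamental group of a curve of type $(g,k)$, that is, of genus $g$ with $k$ punctures, and assume that $\chi:=2g-2+k$ is positive. By Deligne \cite{De87}, a given curve carries finitely many local systems of rank $n$ that underlie a polarized variation of $\Z$-Hodge structure ($\Z$-PVHS). Engel and Tayou \cite{ET} showed that for $\Q$-anisotropic monodromy, finiteness persists when the curve, or any smooth variety, moves in a family. They also showed that the corresponding flat connections form an algebraic variety.

Their theorem fixes the rank and the family, and it gives no count. This raises three questions:
\begin{enumerate}
\item[(Q1)] How many representations occur?
\item[(Q2)] Can the rank be allowed to vary?
\item[(Q3)] Can the family be replaced by a numerical invariant?
\end{enumerate}

Symmetric powers show that something must be bounded in Q2. The following quantity is enough.

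\begin{definition}
Let $\rho\colon\Pi\to\GL_n(\Z)$ be semisimple over $\Q$. Decompose $\rho\otimes\C$ into irreducible summands, and discard those which are unitary with infinite image. The \emph{reduced rank} of $\rho$ is the dimension of what remains. As in \cite{ET}, a $\Z$-PVHS is \emph{$\Q$-anisotropic} if the Zariski closure of its monodromy group contains no non-trivial $\Q$-split torus.
\end{definition}

For example, a compact Shimura curve over a totally real field $K$ carries a $\Z$-PVHS of rank $3[K:\Q]$ and reduced rank $3$. So a bound on the reduced rank places no a priori bound on the degree of the trace field.

We let the mapping class group $\Mod_{g,k}$ permute the punctures, and we put $0^0=1$.

\begin{theorem}\label{count}
For each $n$ there is a constant $C$ such that, for all $(g,k)$:
\begin{enumerate}
\item Up to $\GL_n(\Z)$-conjugacy and $\Mod_{g,k}$, at most $C^{\chi}g^{2g}$ representations $\Pi_{g,k}\to\GL_n(\Z)$ underlie a $\Q$-anisotropic $\Z$-PVHS on some curve of type $(g,k)$.
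\item Up to $\GL_n(\Z)$-conjugacy, at most $C^\chi$ of them do so on any one curve.
\end{enumerate}
If $n\geq3$ and $k=0$, the number in (1) is at least $(cg)^{2g}$ for an absolute constant $c>0$, even up to $\GL_n(\C)$-conjugacy.
\end{theorem}

\begin{theorem}\label{allranks}
For each $r$ there is a constant $C$ such that, for all $(g,k)$:
\begin{enumerate}
\item Every $\Z$-PVHS of reduced rank at most $r$ on a curve of type $(g,k)$, whether $\Q$-anisotropic or not, has rank at most $C\log3\chi$.
\item Consider the representations of $\Pi_{g,k}$, of all ranks together, which underlie a $\Q$-anisotropic $\Z$-PVHS of reduced rank at most $r$ on some curve of type $(g,k)$. Up to isomorphism over $\C$ and $\Mod_{g,k}$, there are at most $(\log3\chi)^{C\chi}g^{2g}$ of them.
\item Up to isomorphism over $\C$, at most $(\log3\chi)^{C\chi}$ of them occur on any one curve.
\end{enumerate}
\end{theorem}

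In particular, for $k=0$ and $r\geq3$, the number $N_r(g)$ in Theorem \ref{allranks}(2) satisfies
\[\lim_{g\to\infty}\frac{\log N_r(g)}{g\log g}=2.\]
The bounds in Theorem \ref{count}(2), in Theorem \ref{allranks}(1) for $r\geq3$, and in Theorem \ref{allranks}(3) for $r\geq6$ are also optimal up to the value of $C$, see \S\ref{lower}.

The limit $2$ was found for arithmetic Riemann surfaces by Belolipetsky, Gelander, Lubotzky and Shalev \cite{BGLS}. Those correspond to the variations whose period map is a uniformization. Kahn and Markovic \cite{KM} found the same growth for surface subgroups of a fixed closed hyperbolic $3$-manifold. Here the ambient arithmetic group varies, and the monodromy may have infinite index in it.

For Q3, let $\vol(\bV)$ be the degree of the Griffiths bundle on the period image of $\bV$, see \S\ref{images}.

\begin{theorem}\label{volume}
Fix $r$ and $v\geq2$. Consider all $\Q$-anisotropic $\Z$-PVHS $\bV$ of reduced rank at most $r$ with $\vol(\bV)\leq v$, on all smooth connected quasi-projective varieties. Their ranks are at most $C_r\log v$, and their monodromy groups form finitely many conjugacy classes. In rank $n$, there are at most $v^{C_nv}$ classes under $\GL_n(\Z)$.
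\end{theorem}

This is an analogue, for monodromy groups, of Wang's finiteness theorem for lattices \cite{Wa} and of its quantitative form \cite{BGLM}. For $n\geq 3$ and large $v$, at least $v^{cv}$ classes occur.

Anisotropy is automatic for a $\Q$-irreducible variation with a unitary complex summand. Beyond that we do not remove it from the counting statements, and we do not know whether the same bounds hold without it.

\subsection{The non-abelian Hodge locus in unbounded rank}
Let $\cY\to\cS$ be a topologically trivial family of smooth connected quasi-projective varieties. Write ${\rm NHL}_a(\cY/\cS,\GL_n)\subset M_{\rm dR}(\cY/\cS,\GL_n)$ for the locus of flat connections underlying a $\Q$-anisotropic $\Z$-PVHS. The main theorem of \cite{ET} says that this locus is algebraic, as Simpson conjectured \cite[Conj.~12.3]{Si}, and that its monodromy representations form finitely many $\pi_1(\cS)$-orbits. Together with Theorem \ref{allranks}, it gives:

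\begin{corollary}\label{families}
For each $r$, the points of reduced rank at most $r$ in
\[\bigsqcup_{n\geq1}{\rm NHL}_a(\cY/\cS,\GL_n)\]
form an algebraic variety with finitely many components. Their monodromy representations form finitely many $\pi_1(\cS)$-orbits.
\end{corollary}

This corollary is the only place where the theorem of \cite{ET} is used.

\subsection{Strategy of the proof}
We first study the period image, and then the curve mapping to it.

\subsubsection{Volume and rank}
Horizontal subvarieties of a period domain have exponential volume growth \cite{HT,BT}. On the other hand, Breuillard's height gap \cite{Br} shows that, for an isotypic variation of rank $n$, only polynomially many monodromy elements move a point by less than $cn$. This use of the height gap is due to Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} in the case of lattices. Hence balls of radius $cn$ in the period image have volume exponential in $n$. This bounds both the rank and the diameter.

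\subsubsection{Counting}
Every curve contains a filling graph with $O(\chi)$ edges, whose endpoints have nearby period images. For edges crossing a long collar, we prove a quantitative form of the collar estimate of \cite{ET}. Following \cite{Mas,KM}, we count the graphs, which gives the factor $g^{2g}$, and record the images of the vertices in a net. It remains to count the possible ambient arithmetic groups. The diameter bound and a reduction argument for the lattice show that these contribute only $e^{O(\chi)}$.

\subsection{Organization of the paper}
\S\ref{vhs} contains the Hodge theory we need. In \S\ref{rank} we bound rank and diameter in terms of volume. In \S\ref{graphs} we count local systems on a fixed graph and prove Theorem \ref{volume}. The upper bounds for curves are proved in \S\ref{curves}, and the lower bounds in \S\ref{lower}.

\section{Variations of Hodge structures}\label{vhs}

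Fix $r$. All variations have reduced rank at most $r$. The letters $C,c$ denote positive constants which depend only on $r$ and may change from line to line. For statements in a fixed rank $n$, we take $r=n$.

\subsection{Monodromy}
Let $\bV$ be a $\Z$-PVHS of rank $n$ on a smooth connected quasi-projective variety $Y$, with fiber $V_\Z$ and monodromy group $\Gamma\subset\GL(V_\Z)$. Let $\bfH$ be the Zariski closure of $\Gamma$, possibly disconnected, and let $A\subset{\rm End}(V_\Q)$ be the $\Q$-span of $\Gamma$. Put
\[\Lambda:=\bfH(\Q)\cap\GL(V_\Z),\qquad\text{so that}\quad\Gamma\subset\Lambda\subset\bfH(\Q)\subset A.\]

By \cite[1.12, 1.13]{De87}, there is a decomposition of complex variations $\bV_\C=\bigoplus\mathbb S_i\otimes M_i$. The $M_i$ are constant, and the $\mathbb S_i$ are distinct irreducible local systems, each carrying a polarizable complex variation which is unique up to shift. We call the $\mathbb S_i$ the \emph{constituents}. The group $\bfH^0$ is semisimple \cite{An}. So $\bV$ is $\Q$-anisotropic if and only if $\bfH(\Q)$ has no non-trivial unipotent element, and then all its elements are semisimple \cite[\S11]{BHC}.

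Let $V''$ be the sum of the isotypic components whose constituent is unitary with infinite monodromy, and let $V'$ be the sum of the others. This gives an orthogonal decomposition of real variations
\[V_\R=V'\oplus V'',\qquad r':=\dim V'\leq r.\]
By the uniqueness above, the Hodge decomposition and the Hodge metric are flat on $V''$. Hence $\bfH(\R)$ acts isometrically on $V''$. Irreducibility, unitarity and finiteness can be read off from the Zariski closure, so the subspaces $V'$ and $V''$ depend only on $\bfH$.

We call $\bV$ \emph{isotypic} if $V_\Q$ is a multiple of one irreducible $\Q$-representation of $\Gamma$. Its constituents are then Galois conjugate.

\begin{lemma}\label{isotypic}
The algebra $A$ acts faithfully on $V'$. The representation $V_\Q$ has at most $r$ isotypic components, and each underlies a $\Z$-PVHS $\bW$. If $\bV$ is $\Q$-anisotropic, or if $\bW$ has rank greater than $r$, then $\bW$ is $\Q$-anisotropic.
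\end{lemma}

\begin{proof}
An isotypic component $W$ is a subvariation by the decomposition above, and we give it the lattice $W\cap V_\Z$. If all its constituents are unitary, its monodromy is bounded and integral, hence finite. So in every case some constituent of $W$ lies in $V'_\C$. An element of $A$ which kills one constituent kills its Galois conjugates. This proves the first two claims.

A quotient of an anisotropic semisimple group is anisotropic. Finally, if $\dim W>r$, then $W$ has a unitary constituent. A rational unipotent element of the Zariski closure of the monodromy of $W$ acts trivially on this constituent, and therefore on $W$.
\end{proof}

\subsection{Period images}\label{images}
Let $X$ be the space of inner products on $V'$, with the $\GL(V')$-invariant distance
\[d(h,h')=\max_{v\neq0}\big|\log\|v\|_h-\log\|v\|_{h'}\big|.\]
It is comparable to the Riemannian distance of the symmetric space. So a $c$-separated subset of a ball of radius $R$ has at most $e^{C(R+1)}$ points.

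Let $\bD$ be the period domain of the polarized real variation $V'$. The Hodge metric defines a proper map $\bD\to X$. We pull back $d$ to a pseudo-distance on $\bD$, with open balls $B(x,R)$. The polarization identifies every Hodge norm with its dual norm, so
\begin{equation}\label{selfdual}
d(x,y)=\max_{v\neq0}\big(\log\|v\|_y-\log\|v\|_x\big)\qquad(x,y\in\bD).
\end{equation}

Let $\omega$ be the Chern form of the Griffiths bundle on $\bD$. It is closed, and on horizontal directions it equals $\frac{i}{2\pi}\tr(\theta\wedge\theta^*)$, where $\theta$ is the Higgs field \cite[\S7]{Gr}. The map $\bD\to X$, the horizontal distribution, and the restriction of $\omega$ to it depend only on the following data: the list of non-zero Hodge numbers, the parities of their indices and of the weight, and which indices are adjacent. So there are finitely many possibilities for given $r$. We use the Schwarz lemma in the following form.

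\begin{theorem}[{\cite[10.1]{Gr}}]\label{schwarz}
A horizontal holomorphic map $\Phi\colon\bH\to\bD$ is $C$-Lipschitz from the hyperbolic distance to $d$, and $\Phi^*\omega$ is at most $C$ times the hyperbolic area form.
\end{theorem}

Suppose that $\bV$ is $\Q$-anisotropic. Let $\wZ\subset\bD$ be the closure of the image of the universal cover of $Y$. Local monodromies at infinity are quasi-unipotent and semisimple, hence of finite order. So on the finite cover of $Y$ given by a torsion-free subgroup of finite index in $\Gamma$, the variation extends to a smooth compactification \cite[9.5]{Gr}. By the proper mapping theorem, $\wZ$ is an irreducible closed analytic subset of $\bD$, and $Z:=\Gamma\backslash\wZ$ is compact. Moreover $\wZ$ is \emph{horizontal}, meaning that its smooth locus is tangent to the horizontal distribution.

\begin{definition}
The \emph{volume} of $\bV$ is $\vol(\bV):=\int_Z\omega^{\dim Z}$. It equals $1$ when $Z$ is a point, in which case $\Gamma$ is finite.
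\end{definition}

If $Y$ is a curve of type $(g,k)$, then Theorem \ref{schwarz} and Gauss--Bonnet give
\begin{equation}\label{arakelov}
\vol(\bV)\leq C\chi.
\end{equation}

\subsection{Volume growth}
Proposition \ref{growth} below is a form of a theorem of Bakker and Tsimerman \cite{BT}, which extends work of Hwang and To \cite{HT}. We give a short proof.

\begin{lemma}\label{psh}
Let $v\neq0$ be a vector in a direct sum of copies of $V'$, and put $\psi(y)=\log\|v\|_y^2$. On any horizontal submanifold of $\bD$,
\[\tfrac{1}{4r^2}\,i\partial\psi\wedge\bar\partial\psi\leq i\partial\bar\partial\psi\leq C\omega.\]
\end{lemma}

\begin{proof}
Restrict to a disk with coordinate $z$, and write $\theta$ for $\theta(\partial_z)$. For the Chern connection $\nabla$ of the Hodge bundles, we have $\nabla_zv=-\theta v$, $\nabla_{\bar z}v=-\theta^*v$ and $\nabla_{\bar z}\theta=0$. Thus
\[\partial_z\|v\|^2=-2\langle\theta v,v\rangle,\qquad\partial_z\partial_{\bar z}\|v\|^2=2\|\theta v\|^2+2\|\theta^*v\|^2.\]
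Scale $v$ to have norm $1$ at the point considered, and put $a=\langle\theta v,v\rangle$. Then
\begin{equation}\label{levi}
\partial_z\psi=-2a,\qquad\partial_z\partial_{\bar z}\psi=2\|(\theta-a)v\|^2+2\|(\theta^*-\bar a)v\|^2.
\end{equation}
This gives the upper bound. Number the non-zero Hodge components of $V'$ in increasing order, and let $H$ act by $j$ on the $j$th one. Then $\|H\|\leq r$ and $\theta=[\theta-a,H]$. Therefore
\[|a|\leq r\big(\|(\theta^*-\bar a)v\|+\|(\theta-a)v\|\big),\]
and the lower bound follows from \eqref{levi}.
\end{proof}

\begin{proposition}\label{growth}
Let $F\subset\bD$ be a horizontal closed analytic subset of pure dimension $m\geq1$. For $x\in F$ and $R\geq1$,
\[\int_{F\cap B(x,R)}\omega^m\geq ce^{cR}.\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{psh} to $v=(e_1,\dots,e_{r'})/\sqrt{r'}$, where $(e_i)$ is an orthonormal basis of $V'$ at $x$. By \eqref{selfdual},
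\[2d(x,\cdot)-\log r\leq\psi\leq2d(x,\cdot).\]
Put $\phi(t)=\int_{F\cap\{\psi<t\}}i\partial\bar\partial\psi\wedge\omega^{m-1}$.

At $x$ we have $a=\tr\theta/r'=0$, so the second expression in \eqref{levi} is $4\tr(\theta\theta^*)/r'$. Hence $i\partial\bar\partial\psi\geq c\omega$ on $F\cap U$, for a neighborhood $U\subset B(x,1)$ of $x$ which does not depend on $F$. On horizontal directions, $\omega$ agrees with an invariant Hermitian metric of $\bD$. Lelong's lower bound for the volume of an analytic set \cite{Le} thus gives $\int_{F\cap U}\omega^m\geq c$, uniformly in $x$ by homogeneity. This proves the proposition for bounded $R$, and shows that $\phi(2)\geq c$.

Let $\kappa$ be a smooth non-increasing function which is $1$ on $(-\infty,t]$ and $0$ on $[t+1,\infty)$, with $|\kappa'|\leq2$. Integration over $F$ is a closed current \cite{Le}, so
\begin{align*}
\phi(t)\leq\int_F\kappa(\psi)\,i\partial\bar\partial\psi\wedge\omega^{m-1}
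&=-\int_F\kappa'(\psi)\,i\partial\psi\wedge\bar\partial\psi\wedge\omega^{m-1}\\
&\leq8r^2\big(\phi(t+1)-\phi(t)\big).
\end{align*}
It follows that $\phi(t)\geq ce^{ct}$ for $t\geq2$. Finally, the upper bound in Lemma \ref{psh} gives $\phi(2R-\log r)\leq C\int_{F\cap B(x,R)}\omega^m$.
\end{proof}

\section{Boundedness of rank and diameter}\label{rank}

In this section $\bV$ is $\Q$-anisotropic of rank $n$. For $h\in X$, put
\[\Lambda(h,R)=\{\gamma\in\Lambda: d(h,\gamma h)\leq R\},\]
and use the same notation for points of $\bD$. This set is finite, since it consists of integral matrices of bounded norm. The eigenvalues $\lambda$ of its elements satisfy $\big|\log|\lambda|\big|\leq R$ on $V'$, and $|\lambda|=1$ on $V''$.

We need two results on heights.

\begin{theorem}[\cite{BM}]\label{kronecker}
Define $\delta_n$ by $e^{\delta_n}=1+1/(30n^2\log6n)$. A non-zero algebraic integer of degree at most $n$, all of whose conjugates have modulus less than $e^{\delta_n}$, is a root of unity.
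\end{theorem}

\begin{theorem}[{\cite[Cor.~1.7]{Br}}]\label{gap}
There are $N\geq1$ and $\eta>0$, depending only on $r$, with the following property. Let $r'\leq r$, and let $S\subset\GL_{r'}(\overline\Q)$ be a finite set containing $1$ which generates a group that is not virtually solvable. Then some element of $S^N$ has an eigenvalue of absolute logarithmic Weil height greater than $\eta$.
\end{theorem}

\begin{lemma}\label{torsion}
Suppose that all eigenvalues of $\gamma\in\Lambda$ on $V'$ have modulus less than $e^{\delta_n}$. Then they are roots of unity of order at most $2n^2$, and $\gamma$ has order at most $(2n^2)^r$.
\end{lemma}

\begin{proof}
The conjugates of these eigenvalues are eigenvalues on $V'$ or on $V''$, so Theorem \ref{kronecker} applies. A root of unity of degree at most $n$ has order at most $2n^2$. The last claim holds because $\gamma$ is semisimple and $\Lambda$ acts faithfully on $V'$.
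\end{proof}

\begin{lemma}\label{solvable}
If $\Delta\subset\Lambda$ is virtually solvable, then $|\Delta\cap\Lambda(h,R)|\leq(2n(1+R))^C$.
\end{lemma}

\begin{proof}
A virtually solvable subgroup of $\GL_{r'}(\C)$ has a triangularizable subgroup of index bounded in terms of $r'$, by theorems of Mal'cev and Platonov \cite[3.6, 10.11]{We}. Let $\Delta_0\subset\Delta$ be such a subgroup for the action on $V'_\C$. Each coset of $\Delta_0$ contributes at most $|\Delta_0\cap\Lambda(h,2R)|$ elements, so it suffices to bound this number.

The diagonal entries define a homomorphism $(\lambda_1,\dots,\lambda_{r'})\colon\Delta_0\to(\C^*)^{r'}$. An element $\gamma$ of its kernel satisfies $(\gamma-1)^{r}=0$ on $V'$, hence in $A$ by Lemma \ref{isotypic}. So the kernel is trivial by anisotropy. Put $\ell=(\log|\lambda_i|)_i$. By Lemma \ref{torsion}, at most $(4n^4)^r$ elements of $\Delta_0$ satisfy $\|\ell\|_\infty<\delta_n$. The same bound therefore holds for the preimage under $\ell$ of any cube of side $\delta_n/2$. Now cover $[-2R,2R]^{r'}$ by such cubes.
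\end{proof}

\begin{proposition}\label{local}
There is a constant $0<c_0\leq1$, depending only on $r$, such that for all $h\in X$:
\begin{enumerate}
\item $|\Lambda(h,R)|\leq(2n)^Ce^{CR}$ for every $R\geq0$.
\item If $\bV$ is isotypic, then $|\Lambda(h,c_0n)|\leq(2n)^C$.
\end{enumerate}
\end{proposition}

\begin{proof}
The representation $V'_\C$ is defined over $\overline\Q$. Let $S=\Lambda(h,R)$, let $\gamma\in S^N$, and let $\lambda$ be an eigenvalue of $\gamma$ on $V'$. List, with multiplicity, the eigenvalues of $\gamma$ on $V_\C$ which are conjugate to $\lambda$. Each conjugate appears equally often, and $\lambda$ is an algebraic integer. So the height of $\lambda$ is the average of $\log^+|\cdot|$ over this list. Each term is at most $NR$, and at most $r$ terms are non-zero.

In particular the height is at most $NR$. If $\bV$ is isotypic, then $V_\C$ is a sum of at least $n/r$ irreducible representations, all Galois conjugate, and each contributes to the list. The height is then at most $r^2NR/n$.

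Take $c_0=\min(1,\eta/(r^2N))$. By Theorem \ref{gap}, $S$ generates a virtually solvable group when $R=c_0$, and also when $R=c_0n$ in the isotypic case. Lemma \ref{solvable} gives (2), and gives (1) for $R=c_0$. For general $R$, cover the ball of radius $R$ about $h$ by $e^{C(R+1)}$ balls of radius $c_0/2$. If $\gamma h$ and $\gamma'h$ lie in the same small ball, then $\gamma^{-1}\gamma'\in\Lambda(h,c_0)$. This proves (1).
\end{proof}

\begin{corollary}\label{balls}
Let $F\subset\bD$ be a $\Gamma$-invariant horizontal closed analytic subset of pure positive dimension, and let $x\in F$. The image of $F\cap B(x,1)$ in $\Gamma\backslash F$ has volume at least $(2n)^{-C}$. If $\bV$ is isotypic and $R_n=\max(1,c_0n/2)$, then the image of $F\cap B(x,R_n)$ has volume at least $ce^{cn}$.
\end{corollary}

\begin{proof}
A $\Gamma$-orbit meets $B(x,R)$ in at most $|\Lambda(x,2R)|$ points. Combine Propositions \ref{growth} and \ref{local}.
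\end{proof}

\begin{theorem}\label{logrank}
We have $n\leq C\log(2+\vol(\bV))$.
\end{theorem}

\begin{proof}
We may assume $n>r^2$. By Lemma \ref{isotypic}, some isotypic component $\bW$ has rank at least $n/r>r$. Its monodromy is infinite, so its period image $Z_W$ has dimension $m'\geq1$. Corollary \ref{balls} gives $\vol(\bW)\geq ce^{cn}$.

Projection to the summand $\bW$ defines a surjective holomorphic map $p\colon Z\to Z_W$. The Higgs field is the direct sum of those of the summands, so $\omega\geq p^*\omega_W\geq0$ on $Z$. With $m=\dim Z$, we get
\[\vol(\bV)\geq\int_Z\omega^{m-m'}\wedge p^*\omega_W^{m'}=\int_{z\in Z_W}\Big(\int_{p^{-1}(z)}\omega^{m-m'}\Big)\,\omega_W^{m'}.\]
For general $z$, the preimage of $p^{-1}(z)$ in $\wZ$ is closed, horizontal and of pure dimension $m-m'$. So the inner integral is at least $(2n)^{-C}$, by Corollary \ref{balls} if $m>m'$ and trivially if $m=m'$. Thus $\vol(\bV)\geq c(2n)^{-C}e^{cn}$.
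\end{proof}

\begin{definition}
Let $T,L\geq1$. We say that $\bV$ is \emph{$T$-generated} if $\Gamma\cap\Lambda(x,T)$ generates $\Gamma$ for every $x\in\wZ$.

An \emph{$L$-skeleton} of $\bV$ consists of a finite connected graph $\cG$, a surjection $\pi_1(\cG)\to\Gamma$, and an equivariant map from the vertices of the universal cover of $\cG$ to $\wZ$ which sends adjacent vertices to points at distance at most $L$. A skeleton induces a $\Z$-local system on $\cG$.
\end{definition}

\begin{proposition}\label{generated}
The variation $\bV$ has a $6$-skeleton with at most $(2n)^C\vol(\bV)$ edges, and it is $T$-generated for $T=1+(2n)^C\vol(\bV)$. If $\bV$ is isotypic, it is $T$-generated for $T=1+Ce^{-cn}\vol(\bV)$.
\end{proposition}

\begin{proof}
If $Z$ is a point, take one vertex with a loop for each element of $\Gamma$, and use Proposition \ref{local}(1). Otherwise let $R\geq1$ and $x_1\in\wZ$. Extend $x_1$ to a maximal set $x_1,\dots,x_s\in\wZ$ whose $\Gamma$-orbits are at mutual distance greater than $2R$. The balls $B(x_i,R)$ have disjoint images in $Z$. So by Corollary \ref{balls}, we have $s\leq(2n)^C\vol(\bV)$ for $R=1$, and $s\leq Ce^{-cn}\vol(\bV)$ for $R=R_n$ in the isotypic case.

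Form the graph with vertices $(\gamma,i)\in\Gamma\times\{1,\dots,s\}$, and with a directed edge from $(\gamma,i)$ to $(\gamma',j)$ whenever $d(\gamma x_i,\gamma'x_j)\leq6R$. It is connected, because the balls $B(\gamma x_i,3R)$ cover the connected set $\wZ$. The group $\Gamma$ acts freely on it, and the quotient $\cG$ is a $6R$-skeleton with $s$ vertices. Loops of fewer than $2s$ edges generate $\pi_1(\cG)$, so $\Gamma\cap\Lambda(x_1,12Rs)$ generates $\Gamma$. Since $R_n\leq n$, this gives both values of $T$.

Finally let $R=1$, and count the edges leaving $(1,i)$. The orbits are $2$-separated, so at most $C$ values of $j$ occur. Each occurs for at most $|\Lambda(x_j,12)|\leq(2n)^C$ elements $\gamma'$.
\end{proof}

\section{Local systems on graphs}\label{graphs}

To count the possible groups $\bfH$, we need a basis of the lattice in which the generators of $\Gamma$ are small matrices. The constant in the next lemma is absolute.

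\begin{lemma}\label{basis}
Let $\Gamma\subset\GL(V_\Z)$ act semisimply on $V_\Q$, where $V_\Z$ has rank $n$. Suppose that $\Gamma$ has a symmetric generating set of operator norm at most $e^T$ for a Euclidean norm $\|\cdot\|$ on $V_\R$, where $T\geq1$. Then there is a basis of $V_\Z$, with coordinate norm $|\cdot|$, and an element $z\in\GL(V_\R)$ commuting with $\Gamma$, such that
\[\big|\log\|zv\|-\log|v|\big|\leq(2n)^CT\qquad\text{for all }v\neq0.\]
\end{lemma}

\begin{proof}
Call a quantity \emph{controlled} if it is at most $\exp((2n)^CT)$.

We first show that every invariant subspace $W\subset V_\R$ is the image of an equivariant projection $p$ of norm at most $P$, where $P\geq e^T$ is controlled and depends only on $n$ and $T$. The $\Q$-span $A$ of $\Gamma$ has a basis $(a_i)$ of words of length less than $n^2$ in the generators. The form $\tr(ab)$ on the semisimple algebra $A$ is non-degenerate, and its Gram matrix has controlled integer entries. By Cramer's rule, the dual basis $(a_i^\vee)$ has controlled norm. The element $u=\sum a_ia_i^\vee$ is central. On a complex isotypic component with constituent of dimension $e$ and multiplicity $f$, it acts by $e/f\geq1/n$. So $|\det u|\geq n^{-n}$, and $u^{-1}$ has controlled norm. If $\pi$ is the orthogonal projection onto $W$, then $\sum a_i\pi a_i^\vee$ commutes with $A$, has image in $W$, and equals $u$ on $W$. We take $p=u^{-1}\sum a_i\pi a_i^\vee$.

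Put $t=2(P+2)$. Let $\lambda_1\leq\dots\leq\lambda_n$ be the successive minima of $V_\Z$, attained at independent vectors $v_1,\dots,v_n$. Suppose that $\lambda_{i+1}>2nt\lambda_i$ for some $i$. Let $W$ be the real span of $v_1,\dots,v_i$. Every lattice vector shorter than $\lambda_{i+1}$ lies in $W$, so $W$ is invariant. Also, every point of $W$ is within $n\lambda_i$ of $W\cap V_\Z$. Consider the norm
\[\|v\|'=\|tpv+(1-p)v\|,\]
with successive minima $\lambda_j'$.

On $W$ we have $\|v\|'=t\|v\|$. For $v\in V_\Z\setminus W$,
\[\|v\|'\geq{\rm dist}(v,W)\geq\lambda_{i+1}-n\lambda_i\geq t\lambda_1.\]
Hence $\lambda_1'\geq t\lambda_1$. For $j\leq i$ we have $\|v_j\|'\leq\lambda_n$. For $j>i$, choose $w_j\in W\cap V_\Z$ within $n\lambda_i$ of $pv_j$. Then
\[\|v_j-w_j\|'\leq tn\lambda_i+(1+P)\lambda_n\leq(P+2)\lambda_n.\]
Hence $\lambda_n'\leq(P+2)\lambda_n$, and the ratio $\lambda_n/\lambda_1$ has been at least halved.

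The new norm differs from the old one by an automorphism commuting with $\Gamma$, so the generators keep their operator norms. We may thus repeat the step with the same $P$ and $t$. The process ends with $\lambda_n/\lambda_1\leq(2nt)^n$, which is controlled. Rescale so that $\lambda_1=1$. Then $V_\Z$ has covolume at least $n^{-n}$, and it has a basis of vectors of norm at most $n\lambda_n$ \cite[Ch.~V, Lemma 8]{Ca}. The matrix of this basis in an orthonormal frame therefore has controlled norm, and so does its inverse.
\end{proof}

\begin{proposition}\label{encode}
Fix $n$, numbers $T,L\geq1$, and a connected graph $\cG$ with $E$ edges. Consider all $L$-skeleta with underlying graph $\cG$, of all $T$-generated $\Q$-anisotropic variations of rank $n$. They induce at most
\[\exp\big((2n)^CT+CE(L+\log2n)\big)\]
isomorphism classes of $\Z$-local systems on $\cG$.
\end{proposition}

\begin{proof}
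Fix a rooted spanning tree of $\cG$, and lift it to the universal cover. A skeleton then assigns a point $x_u\in\wZ$ to each vertex $u$. To each remaining edge $e$, from $u$ to $w$, it assigns an element $\gamma_e\in\Gamma$ with $d(x_u,\gamma_ex_w)\leq L$. The $\gamma_e$ determine the local system.

Apply Lemma \ref{basis} to the Hodge norm at the root, and use the resulting basis to identify $V_\Z$ with $\Z^n$. The element $z$ preserves $V'$. Let $h_u\in X$ be the norm $v\mapsto\|zv\|_{x_u}$. Since $z$ commutes with $\Gamma$, the $h_u$ satisfy the same distance bounds as the $x_u$. We count in three steps.

\emph{The group $\bfH$.} The group $\Gamma$ is generated by matrices with entries at most $\exp((2n)^CT)$. Choose such generators one at a time, each outside the Zariski closure of the group generated by the previous ones, until the closure is $\bfH$. We claim that at most $(2n)^C$ are chosen.

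If an integral matrix is congruent to $1$ modulo $3$, then its eigenvalues generate a torsion-free group, so its powers have connected Zariski closure. Hence the closure of any subgroup of $\GL_n(\Z)$ has at most $3^{n^2}$ components. At each step, either the dimension grows or the number of components at least doubles. This proves the claim. So there are at most $\exp((2n)^CT)$ possibilities for $\bfH\subset\GL_n$. Fixing one determines $\Lambda$, $V'$ and $X$.

\emph{The vertices.} Fix a maximal $1$-separated subset of $X$, and choose in it a point $\nu_u$ within distance $1$ of $h_u$. For the root, $\nu_u$ is within $(2n)^CT$ of the restriction of the coordinate norm to $V'$. This leaves at most $\exp((2n)^CT)$ choices. Every other $\nu_u$ is within $L+2$ of the point chosen for the parent of $u$, which leaves at most $e^{CL}$ choices.

\emph{The edges.} We have $\gamma_e\in\Lambda$ and $d(\nu_u,\gamma_e\nu_w)\leq L+2$. Two elements with these properties differ by an element of $\Lambda(\nu_w,2L+4)$. By Proposition \ref{local}(1), there are at most $(2n)^Ce^{CL}$ choices for $\gamma_e$.

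Multiplying these bounds proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
The rank bound is Theorem \ref{logrank}, so it suffices to count in a fixed rank $n$. By Proposition \ref{generated}, $\bV$ is $Cv$-generated and has a $6$-skeleton with at most $Cv$ edges. There are at most $v^{Cv}$ connected graphs of this size. By Proposition \ref{encode}, each carries at most $e^{Cv}$ induced local systems. The induced local system determines $\Gamma$ up to conjugacy in $\GL_n(\Z)$.
\end{proof}

\section{Counting monodromy representations}\label{curves}

Let $\Sigma$ be a curve of type $(g,k)$, with its complete hyperbolic metric and its compactification $\overline\Sigma$. A finite connected graph $\cG\subset\Sigma$ is \emph{filling} if every component of $\overline\Sigma\setminus\cG$ is a disk containing at most one puncture. Then $\pi_1(\cG)\to\pi_1(\Sigma)$ is onto.

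Fix a small absolute constant $\epsilon>0$. The \emph{thin part} of $\Sigma$, where the injectivity radius is less than $\epsilon$, is a disjoint union of cusps and of collars around closed geodesics. Let $P$ be a maximal $\epsilon$-separated subset of its complement, the \emph{thick part}. Comparing areas gives $|P|\leq C\chi$. A \emph{spoke} is a shortest geodesic from a point of $\Sigma$ to $P$.

\begin{lemma}\label{spine}
There is a filling graph $\cG_\Sigma\subset\Sigma$ with vertex set $P$ and at most $C\chi$ edges, each of which is a union of two spokes.
\end{lemma}

\begin{proof}
The Dirichlet polygons of the preimage of $P$ in $\bH$ give a finite cell decomposition of $\overline\Sigma$. It has one face for each point of $P$, and the punctures are among its vertices. Join an interior point of each edge, by spokes, to the centers of the faces on its two sides. This dual graph is filling.

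If the graph has several faces and one of them is unpunctured, delete an edge separating that face from another. The graph remains filling. We finish with $\max(k,1)$ faces, hence with at most $|P|+\chi+1$ edges by Euler's formula.
\end{proof}

The next lemma makes the collar estimate of \cite[\S3]{ET} quantitative. As there, the main input is subharmonicity.

\begin{lemma}\label{collar}
Let $\bV$ be a $\Q$-anisotropic $\Z$-PVHS of rank $n$ on $\Sigma$. Its period map makes $\cG_\Sigma$ an $L$-skeleton of $\bV$, with $L=C\log2n$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the period map on the universal cover. We must bound the distance between the images of the ends of a lifted spoke. Once a spoke meets the thick part, its remaining length is at most $\epsilon$. By Theorem \ref{schwarz}, it suffices to treat an initial arc contained in a component $U$ of the thin part.

Identify the universal cover with a strip $\{x+iy:0<y<M\}$, so that a generator of $\pi_1(U)$ acts by $x\mapsto x+1$. Here $M=\infty$ for a cusp. Put $y_*=\min(y,M-y)$. The density of the hyperbolic metric lies between $1/y_*$ and $\pi/(2y_*)$. Since $\epsilon$ is small, the translation-invariant lift of $U$ lies in $\{y_*\geq1\}$.

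Let $M_0=(2n)^{C_0}$, for a large constant $C_0$. If $M\leq M_0$, a vertical segment of length at most $C\log2n$ joins any point of $U$ to the thick part. So the spoke has length at most $C\log2n$, and Theorem \ref{schwarz} applies.

Suppose that $M>M_0$. The monodromy of the generator moves $\Phi(iM_0/2)$ by at most $C/M_0$, with $C$ independent of $C_0$. For $C_0$ large this is less than $\delta_n$. By Lemma \ref{torsion}, the monodromy has finite order $\mu\leq(2n^2)^r\leq M_0/2$. So $\Phi$ has period $\mu$. For $0\neq v\in V'$, put
\[f(y)=\frac1\mu\int_0^\mu\log\|v\|_{\Phi(x+iy)}\,dx.\]
The integrand is subharmonic by Lemma \ref{psh}, so $f$ is convex. Theorem \ref{schwarz} gives $|f'(y)|\leq C/y_*$. Thus $f'\leq C/M$ on $(0,M/2]$, where for a cusp this means $f'\leq0$. In either case,
\[f(y)\leq f(\mu)+C\qquad\text{for }\mu\leq y\leq M/2.\]

In this range a horizontal period has hyperbolic length at most $\pi/2$, so the integrand differs from $f(y)$ by at most $C$. The constants do not depend on $v$. By \eqref{selfdual}, we get $d(\Phi(i\mu),\Phi(x+iy))\leq C$ for all $x$. When $M$ is finite, the same argument applies to the upper half of the strip, and the two halves share the line $y=M/2$. So $\Phi(\{y_*\geq\mu\})$ has diameter at most $C$. Every point with $y_*\geq1$ is within hyperbolic distance $C\log\mu\leq C\log2n$ of this region. The lemma follows.
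\end{proof}

We count filling graphs by the argument of \cite[\S2]{KM}.

\begin{lemma}\label{maps}
Up to orientation-preserving homeomorphism, a surface of type $(g,k)$ has at most $C^Eg^{2g}$ filling graphs with at most $E$ edges.
\end{lemma}

\begin{proof}
We may assume $E\geq\max(1,2g)$. Delete the edges dual to a spanning tree of the dual graph. What remains has one face, so it consists of a spanning tree and $2g$ further edges. Cutting these at their midpoints gives a plane tree with at most $2E$ edges, together with $4g$ marked leaves and a pairing of them. There are at most $C^E$ such marked trees, and at most $(4g)^{2g}$ pairings.

The deleted edges are disjoint chords of the single face. Going around its boundary, we record them by a word of length at most $2E$ in three letters, which stand for a side, the start of a chord, and the end of a chord. Finally, there are at most $2^{E+1}$ ways to choose the punctured faces.
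\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{count}]
Take $r=n$. By \eqref{arakelov} and Proposition \ref{generated}, every variation in question is $C\chi$-generated. By Lemmas \ref{spine} and \ref{collar}, it has $\cG_\Sigma$ as a $C$-skeleton with at most $C\chi$ edges. A local system on $\Sigma$ is determined by its restriction to $\cG_\Sigma$. So Proposition \ref{encode} gives (2).

By Lemma \ref{maps}, the pairs $(\Sigma,\cG_\Sigma)$ fall into at most $C^\chi g^{2g}$ oriented homeomorphism types. Identify all pairs of a given type with one model. The bound of Proposition \ref{encode} depends only on the graph, so all curves of this type together give at most $C^\chi$ local systems on the model. This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{allranks}]
For (1), we may assume that the rank $n$ exceeds $r^2$. Some isotypic component then has rank at least $n/r>r$, and it is $\Q$-anisotropic by Lemma \ref{isotypic}. Apply Theorem \ref{logrank} and \eqref{arakelov} to this component.

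For (2) and (3), fix a homeomorphism type of pairs $(\Sigma,\cG_\Sigma)$. First consider isotypic variations of a given rank $n\leq C\log3\chi$. By Proposition \ref{generated}, they are $T$-generated with $T=1+Ce^{-cn}\chi$. The factor $e^{-cn}$ absorbs any fixed power of $n$, so $(2n)^CT=O_r(\chi)$. Lemma \ref{collar} and Proposition \ref{encode} now bound the number of local systems on the model by
\[\exp(C\chi\log2n)\leq(\log3\chi)^{C\chi}.\]
Summing over $n$ only changes $C$.

Over $\Q$, a general variation is a sum of at most $r$ isotypic ones. The graph $\cG_\Sigma$ depends only on the curve, so it serves for all the summands. Raising the bound to the power $r$ proves (3). Multiplying by the number of homeomorphism types proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{families}]
We may assume that the fibers have positive dimension. They embed in a fixed projective space, with closures and boundaries of bounded degree. A general linear curve section of a fiber therefore has bounded genus and a bounded number of punctures. Its fundamental group surjects onto that of the fiber \cite[Part II, 5.1]{GM}. After removing three more points, we may assume that the curve is hyperbolic.

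Restriction to this curve preserves the rank and the reduced rank. So by Theorem \ref{allranks}(1), only finitely many $n$ contribute. Monodromy is locally constant on ${\rm NHL}_a(\cY/\cS,\GL_n)$, so the points of reduced rank at most $r$ form a union of connected components. The main theorem of \cite{ET}, applied to each of these finitely many $n$, completes the proof.
\end{proof}

\section{Shimura curves and lower bounds}\label{lower}

Let $K$ be a totally real field of degree $e$. Let $B$ be a quaternion division algebra over $K$ which is split at exactly one real place, and let $\cO\subset B$ be a maximal order. Suppose that $\Gamma\subset{\rm PSL}_2(\R)$ is a torsion-free lattice coming from the normalizer of $\cO$ in $B^\times$. It acts by conjugation on the lattice $V_\Z$ of elements of $\cO$ of reduced trace zero.

This action defines a $\Q$-anisotropic $\Z$-PVHS on the compact curve $\Gamma\backslash\bH$, with Hodge numbers $(1,3e-2,1)$. It is polarized, up to sign, by the trace to $\Q$ of the reduced norm. The split place gives the symmetric square of the uniformizing variation, and the other places give unitary summands with infinite monodromy. So the rank is $3e$ and the reduced rank is $3$.

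\begin{proof}[Proof of the lower bound in Theorem \ref{count}]
Adding trivial summands reduces us to $n=3$. Let $B$ have discriminant $6$ over $\Q$. The elements of positive norm normalizing $\cO$ give the triangle group of signature $(2,4,6)$ \cite[\S3]{El}. On the genus $2$ curve $y^2=x^6+1$, the function $x^6+x^{-6}$ has ramification indices exactly $2$, $4$, $6$ over $2$, $-2$, $\infty$, and is unramified elsewhere. So the triangle group contains a surface group $\Gamma_0$ of genus $2$. We view $\Gamma_0$ in ${\rm O}(q,\Z)\subset\GL_3(\Z)$, where $q$ is the reduced norm. It has finite index in ${\rm O}(q,\Z)$, because it is cocompact.

Put $j=g-1$. There are $(j-1)!\,j!$ pairs $(a,b)$ in the symmetric group $S_j$ with $a$ a $j$-cycle. By Cauchy--Schwarz, at least $(j-1)!^2\,j!$ ordered couples of such pairs have equal commutators. Each couple defines a transitive action of $\Gamma_0$ on $j$ letters. Hence $\Gamma_0$ has at least $(j-1)!\,j!$ subgroups of index $j$. Each gives a curve of genus $g$ with a $\Q$-anisotropic $\Z$-PVHS of rank $3$.

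These subgroups are Zariski dense in ${\rm SO}(q)$. An element of $\GL_3(\Z)$ conjugating one to another therefore multiplies $q$ by a scalar, and this scalar is $1$ by comparing discriminants. So each $\GL_3(\Z)$-conjugacy class contains at most $Cj$ of the subgroups. By Theorem \ref{count}(2), any one curve thus arises from at most $C^g$ of them.

If two of the representations agree up to $\Mod_{g,0}$ and $\GL_3(\C)$-conjugacy, then the curves have the same marked length spectrum for suitable markings. They are then isomorphic or complex conjugate. So the number of classes is at least $(j-1)!\,j!/(2C^g)\geq(cg)^{2g}$.
\end{proof}

These variations have volume proportional to $j$. They therefore also give at least $v^{cv}$ conjugacy classes in Theorem \ref{volume}, for $n\geq3$ and large $v$. The $2^{2g}$ characters $\Pi_{g,0}\to\{\pm1\}$ show that Theorem \ref{count}(2) is optimal. For the remaining bounds we have:

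\begin{proposition}
There are compact curves of arbitrarily large genus $g$ carrying a $\Z$-PVHS of reduced rank $3$ and rank at least $c\log g$. There are also compact curves of arbitrarily large genus $g$ carrying at least $(\log g)^{cg}$ non-isomorphic complex local systems which underlie a $\Q$-anisotropic $\Z$-PVHS of reduced rank $6$.
\end{proposition}

\begin{proof}
Given $K$ of degree $e\geq2$ and discriminant $d_K$, choose $B$ as above with at most one ramified prime, lying over $2$. The group of units of norm one which are congruent to $1$ modulo $3\cO$ is torsion-free, and its index among all units of norm one is at most $3^{4e}$. Take its image for $\Gamma$. Shimizu's volume formula \cite{Sh} gives
\[g\leq C^e\,d_K^{3/2}\,\zeta_K(2)\prod_{\mathfrak p\text{ ramified}}(N\mathfrak p-1)\leq C^ed_K^{3/2}.\]
Also $g\to\infty$ as $e\to\infty$, by Theorem \ref{allranks}(1). There are totally real fields of unbounded degree with $d_K^{1/e}$ bounded \cite{Mar}. For these, $3e\geq c\log g$, which proves the first claim.

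For the second, let $p\geq5$ be prime and let $K$ be the maximal real subfield of $\Q(\zeta_p)$. Then $d_K\leq p^e$, so $\log g\leq Cp^2$. Twist $V_\Z\otimes_{\cO_K}\Z[\zeta_p]$ by a character $\xi\colon\Gamma\to\mu_p$. This is the tensor product over $\cO_K$ with a local system of finite monodromy, which preserves the totally positive norm form of $\Q(\zeta_p)/K$. So it is a $\Q$-anisotropic $\Z$-PVHS of reduced rank $6$. Its two non-unitary summands have determinants $\xi^{3}$ and $\xi^{-3}$, so it determines $\xi$ up to inversion. We obtain at least $p^{2g}/2$ local systems, which is at least $(\log g)^{cg}$ for large $p$.
\end{proof}

\end{document}
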